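\documentclass[11pt]{article}
\usepackage{latexsym,amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{Q}[thm]{Question}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\CAlg}{\mathsf{CAlg}}
\newcommand{\Et}{\mathsf{Et}}
\newcommand{\mm}{/\!\!/}
\newcommand{\pf}{\noindent\textit{Proof:} }
\newcommand{\eop}{\hfill $\Box$ \medskip}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\colim}{colim}

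\begin{document}

\title{\textbf{The \'etale homotopy type of the sphere spectrum}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To\"en and Vezzosi attached a Segal topos to the sphere spectrum, using \'etale morphisms of ring spectra which need not be connective or flat, and asked for its homotopy type. We answer their question: this homotopy type is the space $\RP^{\infty}/\RP^{2}$, and it agrees with the \'etale homotopy type of $\Spec\Z$. The comparison with the classical theory holds for every connective commutative ring spectrum with excellent $\pi_{0}$ and bounded homology, in particular for the $p$-local sphere.

The main step is to refine every \'etale covering of such a ring spectrum by a classical one. This fails over $\F_{p}$, and our proof rests on the Segal conjecture. We also describe the chromatic part of the theory: the height $n$ stratum of the \'etale topos of the $E(n)$-local sphere has the homotopy type of the classifying topos of the extended Morava stabilizer group.
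\end{abstract}

\medskip

\textsf{MSC-class:} $14$F$35$; $55$P$43$; $55$P$42$; $18$F$10$; $14$A$30$.

\tableofcontents

\section{Introduction}

In \cite{segal} B. To\"en and G. Vezzosi define the \textit{homotopy shape} of a Segal topos $T$. It is the functor $H_{T}$ sending a space $Y$ to the global sections of the constant stack with fiber $Y$, and it is corepresented by a pro-space $\chi(T)$. Their paper ends with a problem (\cite[Question 5.3.4]{segal}): describe $\chi(T)$ when $T$ is the \'etale topos of the sphere spectrum $\Sph$, and compare it with the \'etale homotopy type of $\Spec \Z$. They ask the same for the $p$-local sphere, and wonder whether the answer is then governed by chromatic homotopy theory. The purpose of this work is to solve this problem. \\

\textbf{The \'etale topos of a ring spectrum.} The \'etale morphisms in question are those of \cite[\S 5]{hagI}: the finitely presented morphisms of commutative ring spectra with vanishing cotangent complex. Coverings are defined by conservativity of base change. There is no flatness or connectivity condition, so the site $\Et(A)$ of a ring spectrum $A$ is in general much larger than the \'etale site of $\pi_{0}A$. For instance, the finite chromatic localizations of the $p$-local sphere are \'etale over it. Even the field $\F_{p}$ has an \'etale covering by a periodic ring spectrum which maps to no field (see Remark \ref{rtate}). \\

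\textbf{The homotopy type of the sphere.} Our main result (Theorem \ref{tsphere}) is that
$$\chi(\Et(\Sph)^{\sim})\;\simeq\;\chi((\Spec\Z)_{et}^{\sim})\;\simeq\;\RP^{\infty}/\RP^{2}.$$
No completion or truncation is involved: the pro-space is an actual space. The first equivalence is a case of a general comparison (Theorem \ref{tcomp}). Let $A$ be connective, with $\pi_{0}A$ excellent and with $H_{*}(A;\F_{p})$ bounded for each prime $p$. Then every \'etale covering of $A$ is refined by one lifted from $\pi_{0}A$, and the \'etale homotopy types of $A$ and of $\Spec\pi_{0}A$ agree. In particular the homotopy type of the $p$-local sphere is that of $\Spec\Z_{(p)}$, and so it has a purely arithmetic description. \\

\textbf{Points with values in fields.} The difficulty is to show that a covering $B$ of $\Sph$ admits a morphism to an ordinary field of characteristic $p$. One would like to kill the negative homotopy groups of $B$, but doing so may destroy the ring. We use the Segal conjecture to construct an invariant which controls this process. It is built from a homology theory $L$, defined on the spectra generated by classifying spaces of finite groups, for which each $BG$ looks like a point. If the invariant of $B$ vanishes, then $B$ annihilates the Brown--Comenetz dual of the sphere, and so $B$ is not a covering. If it does not vanish, a Frobenius argument shows that it survives the killing of any class of negative degree. \\

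\textbf{Chromatic strata.} The Morava theories do appear in the \'etale topos of the $E(n)$-local sphere $L_{n}\Sph$. This topos has a closed stratum complementary to the topos of $L_{n-1}\Sph$, and we prove that the stratum has the homotopy type of $B\G_{n}$, where $\G_{n}$ is the extended Morava stabilizer group (Theorem \ref{tstrata}). The main ingredient is a Hensel lemma for non-connective \'etale algebras (Corollary \ref{chensel}). \\

\noindent\textbf{Related works.} The topology studied here is discussed further in \cite{bnag}. For flat \'etale morphisms the comparison with $\pi_{0}$ is known (\cite[\S 7.5]{HA}). For finite Galois extensions, J. Rognes proved that $\Sph$ is separably closed (\cite{ro}), and A. Mathew computed the Galois group of the $K(n)$-local category (\cite{mat}). These results do not control general \'etale coverings.

Geometric points at finite height are supplied by the chromatic Nullstellensatz of R. Burklund, T. Schlank and A. Yuan (\cite{bsy}). We use it in \S 5, and we follow it in building points by killing classes one at a time. The more delicate situation over $\F_{p}$ is studied by F. Riedel in \cite{ri}. The vanishing of Frobenius on positive homotopy groups comes from B. Bhatt and P. Scholze (\cite[\S 11]{bs}), and a non-connective theory of perfect $\F_{p}$-algebras is developed by Burklund and V. Subramanian in \cite{bus}. Yuan uses the Segal conjecture to study Frobenius over the sphere in \cite{yu}. Our functor $L$ is an instance of M. Bondarko's weight complex construction (\cite{bo}). The cohomology of $\Spec\Z$ used in \S 4.2 is classical, and its topological reformulation may be known to experts. \\

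\noindent\textbf{Notations and conventions.} We identify Segal categories with $\infty$-categories and use \cite{HTT,HA}. Limits, colimits and tensor products are derived. A \textit{ring spectrum} or an \textit{algebra} is $E_{\infty}$ unless we say otherwise, and ordinary rings are viewed as discrete ring spectra. Gradings are homological. We write $D_{j}X=(X^{\otimes j})_{h\Sigma_{j}}$.

For $x\in\pi_{n}B$ we denote by $B\mm x$ the $B$-algebra obtained by freely adding a null-homotopy of $x$. A \textit{finite cell algebra} is obtained from $\Sph$ by finitely many such steps. Every ring spectrum is a filtered colimit of finite cell algebras. For a finite sequence $t=(t_{1},\dots,t_{r})$ in $\pi_{0}B$, the $B$-module $B/t$ is the tensor product over $B$ of the cofibers of the $t_{i}$.

As in \cite[\S 3.3]{segal}, a \textit{stack} is a pre-stack which is local with respect to all local equivalences, that is, a hypercomplete sheaf. The stacks on a site $T$ form the topos $T^{\sim}$. We abbreviate $H_{T^{\sim}}$ to $H_{T}$.

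\section{\'Etale sites of ring spectra}

\subsection{\'Etale morphisms and coverings}

We recall the definitions of \cite[\S 5]{hagI} and \cite[\S 2]{bnag}.

\begin{df}\label{det}
\begin{enumerate}
\item A morphism of ring spectra $A\to B$ is \emph{\'etale} if $B$ is a compact object of $\CAlg_{A}$ and the cotangent complex $\mathbb{L}_{B/A}$ vanishes.
\item A family of \'etale morphisms $\{A\to B_{i}\}$ is an \emph{\'etale covering} if finitely many of the functors $B_{i}\otimes_{A}-$ are jointly conservative on $A$-modules.
\item The \emph{small \'etale site} $\Et(A)$ is the opposite of the category of \'etale $A$-algebras, with these coverings.
\end{enumerate}
\end{df}

The site $\Et(A)$ has finite limits. A morphism is \textit{standard \'etale} if it is flat and is \'etale on $\pi_{0}$. Such morphisms are \'etale, and $\pi_{0}$ identifies standard \'etale $A$-algebras with \'etale $\pi_{0}A$-algebras (\cite[\S 7.5]{HA}). A \textit{standard covering} is the lift of an ordinary \'etale covering. It is an \'etale covering, by faithful flatness.

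For an \'etale $A$-algebra $B$ we write $F_{B}=\Map_{\CAlg_{A}}(B,-)$. This functor has the following two properties.

\begin{itemize}
\item[(F1)] It preserves limits and filtered colimits.
\item[(F2)] It sends square-zero extensions to equivalences. Hence, when $A$ is connective, it inverts surjections of discrete $A$-algebras with nilpotent kernel, and it inverts $R\to\pi_{0}R$ for every connective $A$-algebra $R$ (see \cite[\S 7.4.1]{HA}).
\end{itemize}

\subsection{Comparing homotopy shapes}

\begin{lem}\label{lshape}
Let $\iota:T_{0}\to T$ be a functor between small sites with finite limits, which preserves finite limits and covering families. Suppose that, for each $U\in T_{0}$, every covering family of $\iota U$ is refined by the image of a covering family of $U$. Then $H_{T_{0}}\simeq H_{T}$.
\end{lem}

\pf A morphism of pre-stacks is a local equivalence if and only if it and all its iterated diagonals are locally surjective on $\pi_{0}$. So a left exact functor which preserves local surjections preserves local equivalences.

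This applies to the restriction $\iota^{*}$, by the refinement hypothesis. It also applies to the left adjoint $\iota_{!}$. Indeed, $\iota_{!}$ is left exact by \cite[6.1.5.2]{HTT}. A section of $\pi_{0}\iota_{!}G$ over $V$ is represented by a morphism $V\to\iota U$ and a section of $G$ over $U$, and coverings of $U$ pull back to coverings of $V$. Thus $\iota_{!}$ preserves local surjections. By adjunction, $\iota^{*}$ preserves stacks.

Let $Y\to\underline{Y}$ be the stackification of the constant pre-stack $Y$ on $T$. Then $Y\to\iota^{*}\underline{Y}$ is a local equivalence to a stack, so it is the stackification on $T_{0}$. Evaluating at the terminal object gives the equivalence, naturally in $Y$. \eop

\section{Points with values in fields}

In this section we fix a prime $p$. Let $I$ be the Brown--Comenetz dual of the sphere at $p$, defined by $[X,I]=\mathrm{Hom}(\pi_{0}X,\mathbb{Q}_{p}/\Z_{p})$. We show that a ring spectrum which does not annihilate $I$ maps to a field of characteristic $p$.

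We write $X^{\wedge}$ for the $p$-completion of $X$, and $\one=\Sph^{\wedge}$. Tensor products and extended powers of objects of the category $\Sp^{\wedge}$ of $p$-complete spectra are completed.

\subsection{Classifying spaces and the functor $L$}

Let $\cH\subset\Sp^{\wedge}$ be the full subcategory of the spectra $\one[K]=(\Sigma^{\infty}_{+}K)^{\wedge}$, where $K$ is a finite disjoint union of classifying spaces of finite groups. It is additive, and closed under $\otimes$ and the functors $D_{j}$. Let $\cC\subset\Sp^{\wedge}$ be the stable full subcategory generated by $\cH$. A functor between stable categories is called \textit{polynomial} if it is $d$-excisive for some $d$.

\begin{prop}\label{pext}
Let $\mathcal{D}$ be a stable category.
\begin{enumerate}
\item Every additive functor $\cH\to\mathcal{D}$ extends uniquely to an exact functor $\cC\to\mathcal{D}$.
\item Restriction to $\cH$ is fully faithful on polynomial functors $\cC\to\mathcal{D}$. The same holds for restriction from $\cC\times\cC$ to $\cH\times\cH$.
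\item The category $\cC$ is closed under $\otimes$ and the functors $D_{j}$.
\end{enumerate}
\end{prop}

\pf Carlsson's theorem \cite{ca}, combined with the tom Dieck splitting, computes the following mapping spectrum for every finite $p$-group $P$:
$$\mathrm{map}(\one[BP],\one)\simeq\bigoplus_{(P')}\one[B(N_{P}P'/P')].$$
The sum is over the conjugacy classes of subgroups of $P$. This spectrum is connective and has $\one[BP]$ as a retract. Hence, for $p$-groups $P_{1}$ and $P_{2}$, the spectrum $\mathrm{map}(\one[BP_{1}],\one[BP_{2}])$ is a retract of $\mathrm{map}(\one[BP_{1}\times BP_{2}],\one)$, and so is connective. For any finite group $G$, the transfer makes $\one[BG]$ a retract of $\one[BP]$, where $P$ is a Sylow subgroup. Therefore all mapping spectra between objects of $\cH$ are connective.

It follows that the exact functor from the stable envelope of the additive category $\cH$ to $\Sp^{\wedge}$ is fully faithful, with image $\cC$. This proves (1). By \cite[Theorem 2.19]{bgmn}, restriction identifies $d$-excisive functors on the stable envelope of an additive category with functors of degree at most $d$ on that category. This proves (2). Finally, a polynomial functor which sends $\cH$, or $\cH\times\cH$, into a stable subcategory takes all its values there (\cite[Lemma 2.21]{bgmn}). This proves (3). \eop

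\begin{df}
The functor $L:\cC\to\mathsf{Perf}(\F_{p})$ is the exact extension of the additive functor $H\mapsto H_{0}(H;\F_{p})$ on $\cH$.
\end{df}

Thus $L(\one[BG])=\F_{p}$ for every finite group $G$. By Proposition \ref{pext} (2), the K\"unneth isomorphism for $H_{0}$ extends to a natural equivalence $LX\otimes_{\F_{p}}LY\simeq L(X\otimes Y)$.

\begin{lem}\label{lneg}
For $j,n\geq1$, the homotopy of $L(D_{j}\Sigma^{-n}\one)$ lies in degrees $\leq-n$.
\end{lem}

\pf The sphere $(S^{n})^{\wedge j}$ is the $n$-fold suspension of a finite pointed $\Sigma_{j}$-complex. Its dual is therefore a finite extension of spectra $\Sigma^{-d}\Sigma^{\infty}_{+}(\Sigma_{j}/G)$ with $d\geq n$. So $D_{j}\Sigma^{-n}\one$ is a finite extension of spectra $\Sigma^{-d}\one[BG]$ with $d\geq n$. \eop

\begin{lem}\label{ldelta}
There is a natural transformation $\delta:LX\to L(D_{p}X)$ on $\cC$ with the following properties.
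\begin{enumerate}
\item The composite $L\one\to L(D_{p}\one)\to L\one$ is the identity.
\item The map $\delta$ is zero on $\pi_{a}$ for all $a>0$.
\item The composite $L(X\otimes Y)\to L(D_{p}(X\otimes Y))\to L(D_{p}X\otimes D_{p}Y)$ corresponds to $\delta\otimes\delta$ under the K\"unneth equivalences.
\end{enumerate}
\end{lem}

\pf On finite dimensional $\F_{p}$-vector spaces, $v\mapsto v^{p}$ is a natural linear map $V\to\Sym^{p}V$. By \cite[Theorem 2.19]{bgmn} it extends to a transformation $\delta_{0}:\mathrm{id}\to\Sym^{p}$ on $\mathsf{Perf}(\F_{p})$, where $\Sym^{p}$ now denotes the derived symmetric power. The polynomial functors $L\circ D_{p}$ and $\Sym^{p}\circ L$ agree on $\cH$, hence on $\cC$. We define $\delta$ by applying $\delta_{0}$ to $LX$.

Property (1) is clear. Property (3) holds on $\cH\times\cH$, where all values are discrete and both maps send $x\otimes y$ to $x^{p}\otimes y^{p}$. It then holds in general by Proposition \ref{pext} (2).

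For (2), naturality reduces us to showing that $\delta_{0}$ is null on $\Sigma^{a}\F_{p}$. By naturality of the assembly maps $\Sigma\Sym^{p}V\to\Sym^{p}\Sigma V$, this morphism factors through $\Sigma^{a-1}\Sym^{p}(\Sigma\F_{p})$. By d\'ecalage, $\Sym^{p}(\Sigma\F_{p})\simeq\Sigma^{p}\bigwedge^{p}\F_{p}=0$. \eop

\subsection{A vanishing criterion}

\begin{prop}\label{pvan}
Let $R$ be an associative ring spectrum. Suppose that the unit $\one\to R^{\wedge}$ factors through a morphism $\eta:\one\to Z$ in $\cC$ with $L\eta=0$. Then $R\otimes I\simeq0$.
\end{prop}

\pf Call an exact functor $\Psi:\cC\to\Sp$ \textit{negligible} if there is an integer $j$ such that $\Psi(X)\to\Psi(Z^{\otimes j}\otimes X)$, induced by $\eta^{\otimes j}$, is zero on homotopy groups for all $X\in\cC$. Negligible functors are closed under shifts. They are closed under extensions too, by adding the exponents $j$. \\

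\textit{Step 1.} For $m\geq0$ and $r\geq1$, let $\Psi_{m,r}$ be the exact extension of the additive functor $H\mapsto\tau_{\leq m}(H/p^{r})$ on $\cH$. We claim that $\Psi_{m,r}$ is negligible.

The groups $\pi_{i}(H/p^{r})$ are killed by $p^{2r}$. Using the Postnikov and $p$-adic filtrations on $\cH$, we see that $\Psi_{m,r}$ is a finite extension of shifts of the exact extensions $E_{M}:\cC\to\mathsf{Mod}(\F_{p})$ of the functors
$$M(H)=p^{s}\pi_{i}(H/p^{r})\,/\,p^{s+1}\pi_{i}(H/p^{r}).$$
The products $\pi_{0}H\otimes\pi_{i}(H'/p^{r})\to\pi_{i}((H\otimes H')/p^{r})$ induce natural maps
$$H_{0}(H;\F_{p})\otimes M(H')\to M(H\otimes H'),$$
which are isomorphisms for $H=\one$. By Proposition \ref{pext} they extend to natural maps $LX\otimes_{\F_{p}}E_{M}(Y)\to E_{M}(X\otimes Y)$, which are equivalences for $X=\one$. Hence $E_{M}(\eta\otimes Y)$ factors through $L\eta\otimes E_{M}(Y)=0$. So each $E_{M}$ is negligible, and the claim follows. \\

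\textit{Step 2.} Let $W$ be a finite spectrum, and let $a:\one\to W^{\wedge}$ factor through $\eta^{\otimes j}$ for every $j$. We claim that $a=0$.

Since $\cC$ is a full subcategory, these factorizations take place in $\cC$. By Step 1, $\Psi_{m,r}(a)$ is zero on homotopy groups. The maps $H\to\tau_{\leq m}(H/p^{r})$ extend to a transformation $X\to\Psi_{m,r}(X)$ of exact functors on $\cC$. On $W^{\wedge}$ it is the canonical map
$$W^{\wedge}\to W\otimes\tau_{\leq m}(\Sph/p^{r}).$$
By naturality, this map kills the class $a\in\pi_{0}W^{\wedge}$. Taking $m$ large shows that $a$ is divisible by $p^{r}$. This holds for all $r$, so $a=0$. \\

\textit{Step 3.} Let $b:V\to R$ be a map from a finite spectrum, and let $f:R\to\Sigma^{d}\one$ be any map. For every $j$, the multiplication of $R$ lets us factor $b^{\wedge}$ through $\eta^{\otimes j}\otimes V^{\wedge}$. Step 2, applied to $W=\Sigma^{d}V^{\vee}$, gives $f\circ b=0$.

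Now $\mathrm{map}(I,I)\simeq\one$, as one checks on homotopy groups. So $[X,\Sigma^{d}\one]$ is the $\mathbb{Q}_{p}/\Z_{p}$-dual of the $p$-torsion group $\pi_{d}(X\otimes I)$, for any spectrum $X$. Therefore $b\otimes I$ is zero on homotopy groups. Since $R$ is a filtered colimit of finite spectra, $R\otimes I\simeq0$. \eop

\subsection{Filtered rings and Frobenius}

A \textit{filtered spectrum} $X$ is a sequence $F_{0}X\to F_{1}X\to\cdots$ of spectra. We write $|X|$ for its colimit and $X(w)$ for its shift, with $F_{v}X(w)=F_{v-w}X$ and $F_{v}X(w)=0$ for $v<w$. An ordinary spectrum is given the constant filtration. Filtered spectra are symmetric monoidal for the Day convolution
$$F_{v}(X\otimes Y)=\colim_{i+j\leq v}F_{i}X\otimes F_{j}Y.$$
The functor $|-|$ is symmetric monoidal and preserves colimits. A \textit{filtered ring} is a commutative algebra for this product.

\begin{df}
A filtered spectrum $X$ is \emph{tame} if $(F_{v}X)^{\wedge}\in\cC$ for all $v$. In this case we set
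$$\Lambda X=\colim_{v}L((F_{v}X)^{\wedge})\in\mathsf{Mod}(\F_{p}).$$
A tame filtered ring $B$ is \emph{essential} if the class $1\in\pi_{0}\Lambda B$ defined by the unit is non-zero.
\end{df}

Tame objects are closed under finite colimits and tensor products. The functor $\Lambda$ is exact, and $\Lambda X\otimes_{\F_{p}}\Lambda Y\simeq\Lambda(X\otimes Y)$.

Fix $n\in\Z$ and $w\geq1$. The free filtered ring on $\Sigma^{n}\Sph(w)$ is
$$P=\Sph\oplus\overline{P},\qquad\overline{P}=\bigoplus_{j\geq1}(D_{j}\Sigma^{n}\Sph)(jw).$$
It is tame, and it is augmented by sending the generator to zero. Let $N$ and $N'$ be tame $P$-modules. The $r$-th normalized term of their bar construction is $N\otimes\overline{P}^{\otimes r}\otimes N'$, which vanishes in filtration less than $r$. In each filtration degree the realization is therefore a finite colimit. Hence $N\otimes_{P}N'$ is tame, and
\begin{equation}\label{ebar}
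\Lambda(N\otimes_{P}N')\simeq\colim_{[r]\in\Delta^{op}}\Lambda(N\otimes P^{\otimes r}\otimes N').
\end{equation}

Let $B$ be a tame filtered ring and $x\in\pi_{n}|B|$. Choose a lift of $x$ to some $F_{w}B$ with $w\geq1$. The lift defines a morphism $P\to B$, and we set $B\mm x=B\otimes_{P}\Sph$. This is a tame filtered ring with colimit $|B|\mm x$. In particular, every finite cell algebra is the colimit of a tame filtered ring.

\begin{lem}\label{lfrob}
For tame filtered rings $B$ there is a natural map $\varphi:\Lambda B\to\Lambda B$ with $\varphi(1)=1$. If $B$ and $B'$ are tame filtered rings, $a\in\pi_{d}\Lambda B$ with $d>0$, and $b\in\pi_{*}\Lambda B'$, then $\varphi(a\otimes b)=0$ in $\pi_{*}\Lambda(B\otimes B')$.
\end{lem}

\pf We omit completions from the notation. Multiplication gives maps $D_{p}F_{v}B\to F_{pv}B$, natural in $v$ and $B$. Define $\varphi$ as the colimit of the composites
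$$L(F_{v}B)\stackrel{\delta}{\longrightarrow}L(D_{p}F_{v}B)\longrightarrow L(F_{pv}B).$$
Lemma \ref{ldelta} (1) gives $\varphi(1)=1$.

Represent $a$ in $L(F_{i}B)$ and $b$ in $L(F_{j}B')$. The multiplication map
$$D_{p}(F_{i}B\otimes F_{j}B')\to F_{p(i+j)}(B\otimes B')$$
factors through $D_{p}F_{i}B\otimes D_{p}F_{j}B'$. By Lemma \ref{ldelta} (3), $\varphi(a\otimes b)$ is the image of $\delta(a)\otimes\delta(b)$. This is zero by Lemma \ref{ldelta} (2). \eop

\begin{prop}\label{pkill}
Let $B$ be essential and let $x\in\pi_{n}|B|$ with $n<0$. Then $B\mm x$ is essential.
\end{prop}

\pf By (\ref{ebar}), $\Lambda(B\mm x)$ is the realization of $[r]\mapsto\Lambda(B\otimes P^{\otimes r})$. The skeletal filtration gives a spectral sequence with
$$E^{1}_{r,s}=\pi_{s}\Lambda(B\otimes\overline{P}^{\otimes r}).$$
The bar construction is a simplicial filtered ring, so $\varphi$ acts on this spectral sequence. The non-zero class $1\in E^{1}_{0,0}$ dies in $\pi_{0}\Lambda(B\mm x)$ only if it is hit by a differential $d^{r}:E^{r}_{r,1-r}\to E^{r}_{0,0}$ with $r\geq1$.

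By Lemma \ref{lneg}, the homotopy of $\Lambda(\overline{P}^{\otimes r})$ lies in degrees $\leq-r$. So $E^{1}_{r,1-r}$ is spanned by classes $a\otimes b$ with $a\in\pi_{*}\Lambda B$ of degree at least $1$. By Lemma \ref{lfrob}, $\varphi$ is zero on $E^{1}_{r,1-r}$, and hence on its subquotient $E^{r}_{r,1-r}$.

Suppose that $1$ is non-zero in $E^{r}_{0,0}$ and equals $d^{r}y$. Then $1=\varphi(1)=d^{r}\varphi(y)=0$, a contradiction. \eop

Classes of degree zero are handled by a comparison with Koszul complexes. For a finite sequence $s$ in $\pi_{0}F_{w}B$, let $B/s$ be the tensor product over $B$ of the cofibers of the maps $s_{i}:B(w)\to B$. Let $B\mm s$ be the tensor product over $B$ of the $B\mm s_{i}$. Both are tame.

\begin{lem}\label{lkos}
There is a map $B/s\to B\mm s$ of filtered modules under $B$ which becomes an equivalence after applying $\Lambda$.
\end{lem}

\pf Take $n=0$ in the definition of $P$, and let $K$ be the cofiber of the multiplication by the generator $P(w)\to P$. The augmentation factors through a map of $P$-modules $K\to\Sph$. As a filtered spectrum, $K$ is the sum of $\Sph$ and of shifts of the cofibers of
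$$\Sigma^{\infty}_{+}B\Sigma_{j-1}\to\Sigma^{\infty}_{+}B\Sigma_{j},\qquad j\geq1.$$
These maps are isomorphisms on $H_{0}$, so $\Lambda K\simeq\Lambda\Sph$. By (\ref{ebar}) and the K\"unneth formula, $\Lambda(N\otimes_{P}K)\simeq\Lambda(N\otimes_{P}\Sph)$ for every tame $P$-module $N$. This allows us to replace the factors $B/s_{i}$ by $B\mm s_{i}$ one at a time. \eop

\subsection{Existence of points}

\begin{thm}\label{tpoints}
Let $C$ be a ring spectrum and let $t=(t_{1},\dots,t_{r})$ be a sequence in $\pi_{0}C$, with $r\geq0$. If $(C/t)\otimes I\not\simeq0$, there is a morphism from $C$ to a field of characteristic $p$ which sends each $t_{i}$ to zero.
\end{thm}

\pf Suppose first that $C$ is a finite cell algebra, and write $C=|B|$ with $B$ tame. Lift the elements $s_{i}=t_{i}^{2}$ to some $F_{w}B$ with $w\geq1$.

The associative ring spectrum $R=\mathrm{End}_{C}(C/t)$ acts on $C/t$, so $R\otimes I\not\simeq0$. It is the tensor product over $C$ of the $\mathrm{End}_{C}(C/t_{i})$. Since $t_{i}^{2}$ acts as zero on the cofiber of $t_{i}$, the unit of $R$ factors through $C/s=|B/s|$. Apply Proposition \ref{pvan} to the maps $\one\to(F_{v}(B/s))^{\wedge}$: none of them is killed by $L$. So $1\neq0$ in $\pi_{0}\Lambda(B/s)$, and by Lemma \ref{lkos} the filtered ring $B_{0}=B\mm s$ is essential.

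Finite cell algebras have countable homotopy groups. We can therefore construct a sequence $B_{0}\to B_{1}\to\cdots$, where $B_{k+1}=B_{k}\mm x_{k}$ with $x_{k}$ of negative degree, such that every class of negative degree in every $|B_{k}|$ is eventually killed. The ring spectrum $C'=\colim_{k}|B_{k}|$ is connective. By Proposition \ref{pkill}, each $B_{k}$ is essential.

If $p$ were invertible in $\pi_{0}C'$, the unit would be divisible by $p$ in some $\pi_{0}F_{v}B_{k}$, and then it would vanish in $\pi_{0}\Lambda B_{k}$. So the ring $\pi_{0}C'/p$ is non-zero and maps to a field $K$. The composite $C\to C'\to\pi_{0}C'\to K$ kills the $t_{i}^{2}$, hence the $t_{i}$.

In general, write $C$ as the colimit of finite cell algebras $C_{\alpha}$ over a directed set, with compatible lifts of $t$. Since $C/t\simeq C\otimes_{C_{\alpha}}C_{\alpha}/t$, each $C_{\alpha}$ satisfies the hypothesis. So there are morphisms $C_{\alpha}\to K_{\alpha}$ to fields of characteristic $p$ which kill $t$. The induced morphisms $C_{\alpha}\to\prod_{\beta\geq\alpha}K_{\beta}$ are natural in $\alpha$, and they give
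$$C\longrightarrow\colim_{\alpha}\prod_{\beta\geq\alpha}K_{\beta}.$$
The target is a non-zero discrete $\F_{p}$-algebra in which $t$ vanishes, so it maps to a field. \eop

The hypothesis of the theorem will be checked using the following observation.

\begin{lem}\label{lbdd}
Let $N$ be a spectrum such that $H_{*}(N;\F_{p})$ is non-zero and bounded above. Then $N\otimes I\not\simeq0$.
\end{lem}

\pf Let $I'$ be the fiber of $p:I\to I$. Its homotopy groups are finite $p$-groups, and $\tau_{\geq0}I'=\F_{p}$. Let $d$ be the top degree of $H_{*}(N;\F_{p})$. The spectrum $\tau_{\leq-1}I'$ is a filtered colimit of finite extensions of spectra $\Sigma^{-i}\F_{p}$ with $i\geq1$. So $N\otimes\tau_{\leq-1}I'$ has no homotopy in degrees $\geq d$, and $\pi_{d}(N\otimes I')\cong H_{d}(N;\F_{p})\neq0$. \eop

\section{Comparison with the classical \'etale topology}

\subsection{The comparison theorem}

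In characteristic zero, points are produced directly from the vanishing of the cotangent complex.

\begin{lem}\label{lzero}
Let $\kappa$ be a field of characteristic zero. Every non-zero \'etale $\kappa$-algebra $B$ maps to a field extension of $\kappa$.
\end{lem}

\pf Represent $B$ by a commutative differential graded algebra. Let $\mathfrak{a}$ be the ideal generated by the odd elements and their differentials. If $1\in\mathfrak{a}$, the Leibniz rule gives $1=\nu+dc$ with $\nu$ in the ideal generated by the odd elements. Then $\nu$ is a nilpotent cycle homologous to $1$, which contradicts $B\not\simeq0$.

So $B/\mathfrak{a}$ is a non-zero evenly graded ring with zero differential. Forget its grading and choose a homomorphism $e$ from it to a field $K$. Then $x\mapsto e(x)u^{\deg(x)/2}$ defines a morphism $B\to K[u^{\pm1}]$, where $u$ has degree $2$.

Adjoin to $K[u^{\pm1}]$ an exterior generator $\epsilon$ of degree $-1$, and set $du=u\epsilon$. The result is the square-zero extension of $K[u^{\pm1}]$ classified by the derivation $u\,\partial/\partial u$. By (F2), our morphism lifts to it. Since $d(u^{k})=ku^{k}\epsilon$, this extension is quasi-isomorphic to its subalgebra $K\oplus K\epsilon$, which maps to $K$. \eop

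\begin{thm}\label{tcomp}
Let $A$ be a connective ring spectrum. Suppose that $\pi_{0}A$ is excellent, and that $H_{*}(A;\F_{p})$ is bounded above for each prime $p$.
\begin{enumerate}
\item Every \'etale covering of $A$ is refined by a standard covering.
\item The topoi $\Et(A)^{\sim}$ and $(\Spec\pi_{0}A)_{et}^{\sim}$ have the same homotopy shape.
\end{enumerate}
\end{thm}

\pf (1) Put $R=\pi_{0}A$. Let $\{A\to B_{i}\}$ be an \'etale covering, and let $\mathfrak{q}$ be a prime ideal of $R$, with residue field $\kappa$. It is enough to find an index $i$ and a morphism of $A$-algebras $B_{i}\to A'$, where $A'$ is standard \'etale and the image of $\Spec\pi_{0}A'$ contains $\mathfrak{q}$. \\

\textit{Step 1: some $F_{B_{i}}(K)$ is non-empty, for a field extension $K$ of $\kappa$.} If $\kappa$ has characteristic zero, some $B_{i}\otimes_{A}\kappa$ is non-zero by conservativity, and Lemma \ref{lzero} applies.

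Suppose that $\kappa$ has characteristic $p>0$. Choose a finite sequence $t$ of generators of $\mathfrak{q}$, and put $N=A_{\mathfrak{q}}/t$. The mod $p$ homology of $N$ is bounded above, and it equals $\kappa$ in degree zero. By Lemma \ref{lbdd}, the $A$-module $N\otimes I$ is non-zero. By conservativity, $B_{i}\otimes_{A}N\otimes I\not\simeq0$ for some $i$. Theorem \ref{tpoints}, applied to $C=B_{i}\otimes_{A}A_{\mathfrak{q}}$, gives a morphism from $C$ to a field $K$ which kills $t$. Since $A$ is connective, the composite $A\to K$ factors through $\kappa$. \\

From now on we fix such an index $i$ and write $F=F_{B_{i}}$. \\

\textit{Step 2: $F(\kappa^{s})$ is non-empty, where $\kappa^{s}$ is a separable closure of $\kappa$.} By (F1), $F$ is non-empty on a finitely generated $\kappa$-subalgebra of $K$. By Hilbert's Nullstellensatz, it is then non-empty on a finite purely inseparable extension $K'$ of $\kappa^{s}$.

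Let $K'^{\bullet}$ be the cosimplicial algebra of tensor powers of $K'$ over $\kappa^{s}$. By flat descent and (F1), $F(\kappa^{s})\simeq\Tot F(K'^{\bullet})$. Each multiplication map from a tensor power to $K'$ is surjective with nilpotent kernel. By (F2) the cosimplicial space $F(K'^{\bullet})$ is therefore constant, and $F(\kappa^{s})\simeq F(K')$. \\

\textit{Step 3: lifting.} Let $R^{sh}$ be the strict henselization of $R$ at $\mathfrak{q}$, and let $\widehat{R}$ be its completion. By (F1) and (F2), $F(\widehat{R})\simeq F(\kappa^{s})$. So $F$ is non-empty on a finitely generated $R^{sh}$-subalgebra $R_{1}\subset\widehat{R}$.

The ring $R^{sh}$ is a henselian G-ring. By Artin approximation, a finite system of polynomial equations over $R^{sh}$ with a solution in $\widehat{R}$ has a solution in $R^{sh}$ (\cite[Tags 07QR, 07QY]{stacks}). Hence there is an $R^{sh}$-algebra map $R_{1}\to R^{sh}$, and $F(R^{sh})$ is non-empty. By (F1), $F(R')$ is non-empty for some affine \'etale neighbourhood $\Spec R'$ of $\mathfrak{q}$. Let $A'$ be the standard \'etale $A$-algebra with $\pi_{0}A'=R'$. It is connective, so $F(A')\simeq F(R')$ by (F2). This proves (1). \\

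(2) Every standard \'etale $A$-algebra again satisfies the hypotheses of the theorem. By (1), Lemma \ref{lshape} applies to the functor from affine \'etale $R$-schemes to $\Et(A)$. \eop

\begin{cor}\label{cloc}
The \'etale homotopy types of the ring spectra $\Sph$, $\Sph_{(p)}$ and $\Sph^{\wedge}_{p}$ are those of the schemes $\Spec\Z$, $\Spec\Z_{(p)}$ and $\Spec\Z_{p}$.
\end{cor}

\begin{rmk}\label{rtate}
\emph{The boundedness hypothesis cannot be dropped from part (1) of Theorem \ref{tcomp}. By \cite{man}, the algebra $C^{*}(B\Z/p;\F_{p})$ is presented over $\F_{p}$ by one generator $x$ of degree $-1$ and the relation $x=P^{0}x$, so it is \'etale. Inverting its polynomial class of degree $-2$ gives the Tate construction $\F_{p}^{tC_{p}}$. This is a non-zero \'etale $\F_{p}$-algebra, hence a covering. It is periodic, so it maps to no field.}
\end{rmk}

\subsection{The homotopy type of the sphere spectrum}

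Put $X=\Spec\Z$. The real point $\Spec\mathbb{R}\to X$ has source of homotopy type $\RP^{\infty}$.

\begin{lem}\label{lcoh}
For an odd prime $\ell$ and $r>0$, one has $H^{r}(X;\Z/\ell)=0$. The restriction $H^{r}(X;\Z/2)\to H^{r}(\Spec\mathbb{R};\Z/2)$ is bijective for $r\geq3$, and its source vanishes for $r=1,2$.
\end{lem}

\pf Let $H^{*}_{c}$ be compactly supported cohomology, modified by Tate cohomology at the real place. Artin--Verdier duality says that $H_{c}^{r}(X;\Z/\ell)$ is dual to $\mathrm{Ext}_{X}^{3-r}(\Z/\ell,\G_{m})$ (\cite[II.2.3, II.3.1]{mi}). We have $\Z^{\times}=\{\pm1\}$ and $\mathrm{Pic}(\Z)=\mathrm{Br}(\Z)=0$. So for $r\geq1$ the group $H^{r}_{c}(X;\Z/\ell)$ vanishes, except when $\ell=2$ and $r=2,3$, where it has order $2$. For odd $\ell$ we have $H_{c}^{r}=H^{r}$, which gives the first claim.

Now take coefficients $\Z/2$. Restriction to $\mathbb{R}$ is bijective for $r\geq4$. By Minkowski's theorem $H^{1}(X)=0$, so there is an exact sequence
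$$0\to H^{1}(\mathbb{R})\to H^{2}_{c}(X)\to H^{2}(X)\to H^{2}(\mathbb{R})\to H_{c}^{3}(X)\to H^{3}(X)\to H^{3}(\mathbb{R})\to0.$$
The map $H^{1}(\mathbb{R})\to H_{c}^{2}(X)$ is bijective by counting. The map $H^{2}(X)\to H^{2}(\mathbb{R})=\mathrm{Br}(\mathbb{R})$ is zero, since it factors through $\mathrm{Br}(\Z)$. Hence $H^{2}(X)=0$, the map $H^{2}(\mathbb{R})\to H^{3}_{c}(X)$ is bijective, and $H^{3}(X)\cong H^{3}(\mathbb{R})$. \eop

\begin{thm}\label{tsphere}
For every space $Y$ there are natural equivalences
$$H_{\Et(\Sph)}(Y)\simeq H_{X_{et}}(Y)\simeq\Map(\RP^{\infty}/\RP^{2},Y).$$
Thus the \'etale homotopy type of the sphere spectrum is $\RP^{\infty}/\RP^{2}$.
\end{thm}

\pf The first equivalence is Corollary \ref{cloc}. Put $W=\RP^{\infty}/\RP^{2}$. This space is simply connected and its reduced homology groups are finite $2$-groups, so its homotopy groups are finite.

On truncated spaces, $H_{X_{et}}$ is corepresented by the pro-space $\chi'$ formed by the Postnikov sections of $\chi(X_{et}^{\sim})$. This pro-space refines the Artin--Mazur homotopy type (\cite[\S 5]{hoy}). Since $X$ is normal, \cite[Theorem 11.1]{am} shows that $\chi'$ can be written as a pro-system of connected truncated spaces with finite homotopy groups.

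The pro-group $\pi_{1}\chi'$ is trivial by Minkowski's theorem. By Lemma \ref{lcoh} and the Hurewicz theorem, so is $\pi_{2}\chi'$. Cofiltered limits of finite groups are exact, so the space $\lim\chi'$ is $2$-connected. The map $\RP^{\infty}\to\lim\chi'$ given by the real point is therefore null on $\RP^{2}$, and it induces a morphism $W\to\chi'$.

The map $H^{*}(W;\Z/2)\to H^{*}(\RP^{\infty};\Z/2)$ is injective, with image the part in degree $0$ and in degrees $\geq3$. By Lemma \ref{lcoh}, $W\to\chi'$ is thus an isomorphism on cohomology with coefficients in $\Z/\ell$ for every prime $\ell$, and hence with all finite coefficients. By the profinite Whitehead theorem \cite[Theorem 4.3]{am}, it is an isomorphism on homotopy pro-groups. This proves the theorem for truncated $Y$.

It remains to show that $H_{X_{et}}(Y)\simeq\lim_{m}H_{X_{et}}(\tau_{\leq m}Y)$. The affine \'etale $X$-schemes $U$ without real points form a covering sieve, since $\Z[1/2,\sqrt{-1}]$ and $\Z[1/3,\zeta_{3}]$ are among them. Such a $U$ has cohomological dimension at most $3$ for torsion sheaves (\cite[Exp. X, \S 6]{sga4}) and at most $1$ for sheaves of $\mathbb{Q}$-vector spaces. So it has cohomological dimension at most $4$ for all abelian sheaves.

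Let $G_{m}$ be the constant stack with fiber $\tau_{\leq m}Y$. For $m\geq5$ and $U$ as above, obstruction theory shows that the fibers of $G_{m}(U)\to G_{m-1}(U)$ are $(m-5)$-connected. Hence $\lim_{k}G_{k}\to G_{m}$ is an isomorphism on homotopy sheaves in a range which tends to infinity with $m$. So $\underline{Y}\to\lim_{k}G_{k}$ is a local equivalence between stacks, and therefore an equivalence. \eop

\section{The chromatic strata}

In this last section we fix a prime $p$ and a height $n\geq1$. We write $L_{n}$ for $E(n)$-localization, and refer to \cite{hs} for its basic properties.

\subsection{A Hensel lemma}

\begin{prop}\label{ptrunc}
Let $A\to B$ be any \'etale morphism. For some integers $m$ and $j$, the functor $F_{B}$ extends to a functor $F'$ on $E_{m}$-algebras over $A$ which preserves limits and filtered colimits and takes values in $j$-truncated spaces.
\end{prop}

\pf The category of augmented $B$-algebras is pointed and compactly generated. The object $Z=B\otimes_{A}B$ is compact in it, and $\Sigma^{\infty}Z$ corresponds to $\mathbb{L}_{B/A}=0$ (\cite[\S 7.3]{HA}). By compactness,
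$$\Map(\Sigma^{\infty}Z,\Sigma^{\infty}Z)\simeq\colim_{j}\Map(\Sigma^{j}Z,\Sigma^{j}Z).$$
So the identity of $\Sigma^{j}Z$ is null for some $j$. This says that $B\otimes S^{j}\to B$ is an equivalence, where $-\otimes S^{j}$ denotes the copower in $\CAlg_{A}$.

The category $\CAlg_{A}$ is the limit of the categories of $E_{m}$-algebras over $A$ (\cite[5.1.1.5]{HA}), and the forgetful functors preserve limits and filtered colimits. Its subcategory of compact objects is therefore the colimit, along the left adjoints, of the categories of compact $E_{m}$-algebras (\cite[\S 7.3.5]{HA}). So $B$ is induced from a compact $E_{m}$-algebra $B'$. After increasing $m$, we may assume that $B'\otimes S^{j}\to B'$ is an equivalence. Put $F'=\Map(B',-)$. Then $F'(R)\to\Map(S^{j},F'(R))$ is an equivalence for every $R$, so $F'(R)$ is $j$-truncated. \eop

\begin{cor}\label{chensel}
If $B$ is \'etale over $L_{n}\Sph$, then $L_{K(n)}B$ is a compact object of the category of $K(n)$-local ring spectra.
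\end{cor}

\pf Choose $m$, $j$ and $F'$ as in Proposition \ref{ptrunc}. By Burklund's theorem \cite{bu}, there is a finite spectrum $M$ of type $n$ with an $E_{m+1}$-algebra structure. Its tensor powers form a cosimplicial $E_{m}$-algebra. For an $E(n)$-local ring spectrum $R$ we have
$$L_{K(n)}R\simeq L_{M}R\simeq\Tot(R\otimes M^{\otimes\bullet+1}),$$
by \cite[\S 7]{hs} and \cite[Proposition 2.21]{mnn}. Hence
$$F_{B}(L_{K(n)}R)\simeq\Tot F'(R\otimes M^{\otimes\bullet+1}).$$
The totalization of a cosimplicial $j$-truncated space is computed by a finite limit. So $R\mapsto F_{B}(L_{K(n)}R)$ preserves filtered colimits. This proves the claim, since $K(n)$-local filtered colimits are obtained by localizing the ordinary ones. \eop

\subsection{The stratum of height $n$}

Give $\Et(L_{n}\Sph)$ a second topology $\tau_{n}$, in which a family covers if some finite subfamily is jointly conservative on $K(n)$-local modules. A finite family $\{B\to B_{i}\}$ has this property exactly when it becomes conservative on all $B$-modules once $L_{n-1}B$ is added to it. So the stacks for $\tau_{n}$ form the closed complement of the open subtopos defined by $L_{n-1}\Sph$. We call this the \textit{stratum of height $n$}.

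Let $E$ be the Lubin--Tate spectrum of height $n$ over $\overline{\F}_{p}$. Its automorphism group is the extended Morava stabilizer group $\G_{n}$. Let $\mathsf{Fin}(\G_{n})$ be the site of finite continuous $\G_{n}$-sets, whose stacks form the classifying topos $B\G_{n}$.

\begin{thm}\label{tstrata}
The stratum of height $n$ and the topos $B\G_{n}$ have the same homotopy shape.
\end{thm}

\pf Let $T$ be the opposite of the category of compact $K(n)$-local ring spectra with vanishing $K(n)$-local cotangent complex. Its coverings are defined as for $\tau_{n}$. In this proof, tensor products of $K(n)$-local objects are localized. We apply Lemma \ref{lshape} to two functors with target $T$. \\

\textit{Step 1.} By Corollary \ref{chensel}, $\lambda=L_{K(n)}$ defines a functor $(\Et(L_{n}\Sph),\tau_{n})\to T$. It preserves finite limits and coverings.

As a functor from $E(n)$-local to $K(n)$-local ring spectra, $\lambda$ preserves limits, colimits and trivial square-zero extensions. So it has a left adjoint $\rho$, which sends objects of $T$ to \'etale $L_{n}\Sph$-algebras. The right adjoint of $\lambda$ is fully faithful, so $\lambda\rho\simeq\mathrm{id}$. A covering $\{\lambda B\to R_{i}\}$ is then the image of the $\tau_{n}$-covering $\{B\to B\otimes_{\rho\lambda B}\rho R_{i}\}$. By Lemma \ref{lshape}, the stratum has homotopy shape $H_{T}$. \\

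\textit{Step 2.} The Galois theory of the $K(n)$-local category (\cite{dh}, \cite{ro}, \cite[\S 10]{mat}) gives a contravariant functor $S\mapsto A_{S}$ from $\mathsf{Fin}(\G_{n})$ to $K(n)$-local ring spectra. It sends finite limits to colimits, disjoint unions to products, and surjections to descendable morphisms. Moreover $A_{\G_{n}/U}=E^{hU}$, and $E$ is the $K(n)$-local colimit of the $E^{hU}$ over the open subgroups $U$.

We check that $A_{S}$ belongs to $T$. Choose a finite quotient $G$ of $\G_{n}$ through which the action on $S$ factors. For a $K(n)$-local ring spectrum $R$, Galois descent gives
$$\Map(A_{S},R)\simeq\Map(A_{S},A_{G}\otimes R)^{hG}.$$
Since $A_{S}\otimes A_{G}\simeq\prod_{S}A_{G}$, the space $\Map(A_{S},A_{G}\otimes R)$ is the set of $S$-indexed decompositions of $1\in\pi_{0}(A_{G}\otimes R)$ into orthogonal idempotents. This set is unchanged by square-zero extensions of $R$. It commutes with $K(n)$-local filtered colimits, by Corollary \ref{chensel} applied to $\prod_{S}L_{n}\Sph$. Both properties pass to $G$-fixed points. So we have a functor $\mathsf{Fin}(\G_{n})\to T$ which preserves finite limits and coverings.

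Let $\{A_{S}\to R_{i}\}$ be a covering in $T$. A point $s\in S$ defines a morphism $A_{S}\to E$, and some $R_{i}\otimes_{A_{S}}E$ is a non-zero compact $K(n)$-local $E$-algebra. By the chromatic Nullstellensatz \cite{bsy}, every such algebra maps to $E$. This gives a morphism of $A_{S}$-algebras $R_{i}\to E$. By compactness it factors through $E^{hU}$, for an open subgroup $U$ fixing $s$. As $s$ varies, the maps $\G_{n}/U\to S$ form a covering whose image refines the given one. By Lemma \ref{lshape}, $B\G_{n}$ also has homotopy shape $H_{T}$. \eop

We now know the homotopy type of the $p$-local sphere and that of each stratum. We have not determined how the strata are attached to one another, and this leaves open a form of chromatic convergence.

\begin{Q}
The localization maps $\Sph_{(p)}\to L_{n}\Sph$ induce a morphism of pro-spaces
$$\colim_{n}\chi(\Et(L_{n}\Sph)^{\sim})\longrightarrow\chi(\Et(\Sph_{(p)})^{\sim})\simeq\chi((\Spec\Z_{(p)})_{et}^{\sim}).$$
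Is it an equivalence after profinite completion?
\end{Q}

\end{document}
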